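\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\nabla\times}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\ecc}{\mathfrak{e}}
\newcommand{\sfA}{\mathsf{A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\spec}{spec}
\newcommand{\dett}{\det\nolimits_2}
\newcommand{\HS}{\mathrm{HS}}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{On the instability of vortex rings in Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
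\maketitle

\begin{abstract}
We prove that thin vortex rings are linearly and nonlinearly unstable solutions of the three-dimensional Euler equations, as predicted by Widnall and her collaborators in the 1970s. The result holds for every smooth, compactly supported, monotone core profile and every sufficiently small core radius. The instability acts on the time scale of the binormal curvature flow, is visible in the energy norm modulo rigid motions, and persists for small viscosity. More generally, we show that a smooth ring without swirl, of any thickness, is unstable if its core consists of a single cell whose innermost streamlines are not asymptotically circular. The main step is a Weyl law for the unstable eigenvalues.
\end{abstract}

\section{Introduction}

This paper concerns thin vortex tubes in an ideal incompressible fluid. The vortex filament conjecture predicts that a tube of radius $\eps\ll1$ can stay coherent while its axis moves by binormal curvature flow. Jerrard and Seis \cite{JerrardSeis} derived this law of motion under the assumption that the vorticity stays concentrated. The natural way to remove such an assumption for an open set of data would be to show that the core of the tube is stable. The first test case is the circle, for which exact solutions, the steady vortex rings, are available. This leads to two questions that go back to Kelvin \cite{Kelvin}:
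\begin{itemize}
\item does a slightly bent vortex ring remain close to a vortex ring, and
\item if not, is its departure slow compared with the binormal curvature flow?
\end{itemize}

We answer both questions in the negative. For every smooth, compactly supported, monotone core profile and every small $\eps$, the Euler equations linearized at the ring have infinitely many unstable modes. Arbitrarily small smooth volume-preserving deformations of the ring lead to solutions that leave a fixed $L^2$ neighborhood of the set of all its congruent copies. There are modes that grow by a factor $e$ while the ring travels at most $\frac{64}{27}+o(1)$ times its radius.

The instability is invisible in the reduced descriptions of a filament. It does not appear in the binormal curvature flow, in the straight vortex column, or in the axisymmetric Euler equations. It comes from the term that follows the binormal velocity in the expansion of the Biot--Savart law. This term is a strain, and it carries the same factor $|\log\eps|$.

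Our results do not contradict the vortex filament conjecture, and we do not show that the vorticity spreads. They show that the idealized core on which the classical derivations rest is not dynamically stable, even for the circle. This supports the choice made in \cite{JerrardSeis} to measure concentration in a weak norm that ignores the structure of the core.

The earlier work closest to ours falls into four groups.
\begin{itemize}
\item {\em Experiments and formal asymptotics.} J.~J.~Thomson \cite{Thomson} found thin rings to be stable to long waves, but rings in the laboratory develop short standing waves \cite{WidnallSullivan}. Widnall, Bliss and Tsai \cite{WBT} attributed these to the strain in the core. The mechanism was worked out by formal expansions for strained columns by Moore and Saffman \cite{MooreSaffman}, and for the ring with a uniform core by Widnall and Tsai \cite{WidnallTsai}; see \cite{Saffman} for other cores. It is now called the Widnall instability. A different resonance, which we do not use, was found by Fukumoto and Hattori \cite{FukumotoHattori}.

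\item {\em Short waves.} Bayly \cite{Bayly86} and Waleffe \cite{Waleffe} analyzed the growth of plane waves in a linear flow with elliptical streamlines. The geometric optics method of Friedlander and Vishik \cite{FriedlanderVishik} and Lifschitz and Hameiri \cite{LifschitzHameiri} transfers such growth to general flows, including rings \cite{LifschitzHameiri,HattoriFukumoto}. It detects the essential spectrum of the linearized evolution \cite{Vishik}. It does not provide eigenvalues or nonlinear instability in $L^2$, because the wavelength has to shrink as the time interval grows. A formal passage from streamlines to eigenmodes appears in \cite{Bayly88}.

\item {\em Rings and filaments.} Steady rings were constructed in \cite{Fraenkel,FraenkelBerger}. Within the axisymmetric class without swirl, thin rings remain concentrated \cite{BCM,GallaySverak}, and several families are orbitally stable \cite{Choi,CLQZZ}. Helical filaments were constructed in \cite{DdPMW}. For the Gross--Pitaevskii equation, solutions following any smooth closed embedded binormal flow were recently obtained in \cite{dPJMW}.

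\item {\em Rigorous spectral results.} Gallay and Smets \cite{GallaySmets} proved spectral stability for a large class of straight columns with monotone vorticity. Unstable eigenvalues are known for columns with axial flow \cite{AlbrittonOzanski}, and for a forced ring built from a specially designed unstable planar vortex \cite{ABC}. In those examples the straight column is already unstable.
\end{itemize}
To our knowledge, neither an unstable eigenvalue nor nonlinear instability in the energy norm has previously been proved for thin rings with a monotone core.

Section \ref{S.setting} contains the setting, the results and an outline of the method. Section \ref{S.heur} describes the mechanism on a formal level. The proofs are in Section \ref{S.proofs}, and a lemma on Hill's equation is proved in the appendix.

\section{Mathematical setting and results}\label{S.setting}

\subsection{Notation}

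We use cylindrical coordinates $(r,\varphi,z)$ with frame $(e_r,e_\varphi,e_z)$. Points of the half-plane $\Pi=\{r>0\}$ are written $x=(r,z)$ and $y=(r',z')$. A vector field on $\R^3$ has {\em azimuthal number} $n\in\Z$ if its cylindrical components are $e^{in\varphi}$ times functions on $\Pi$. We then identify it with a map $\Pi\to\C^3$.

We write $[a,b]=a\cdot\nabla b-b\cdot\nabla a$, and $\BS=\curl(-\Delta)^{-1}$ for the Biot--Savart operator. The push-forward of a vector field $w$ by a diffeomorphism $\Phi$ is $\Phi_*w$. The relation $a\lesssim b$ means $a\le Cb$. The constant may depend on the ring, except in Section \ref{S.thin}, where it is independent of $\eps$.

For a Hilbert--Schmidt operator $T$, the regularized determinant is $\dett(1-T)=\det((1-T)e^T)$. We need the following facts \cite[Chapter IV]{GohbergKrein}, \cite[Chapter 9]{Simon}. With $H=T+T^*-T^*T\le 1$,
\begin{gather}
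2\log|\dett(1-T)|=\tr\big(\log(1-H)+H\big)+\tr T^*T\le\|T\|_{\HS}^2,\label{det1}\\
\log\dett(1-T)=-\sum_{j\ge2}\frac{\tr T^j}{j}\qquad\mbox{if }\|T\|<1.\label{det2}
\end{gather}
If $A$ is closed, $B$ is bounded and $(\lambda-A)^{-1}B$ is Hilbert--Schmidt, then $\dett(1-(\lambda-A)^{-1}B)$ is holomorphic in the resolvent set of $A$. In a component where it is not identically zero, its zeros are the eigenvalues of $A+B$, with their algebraic multiplicities.

\subsection{Euler equations and vortex rings}

We write the equations of motion in terms of the vorticity,
\begin{equation}\label{euler}
\partial_t\omega+[u,\omega]=\nu\Delta\omega,\qquad u=\BS\omega.
\end{equation}
The Euler equations are the case $\nu=0$.

\begin{definition}\label{D.ring}
A {\em vortex ring} is a solution of the Euler equations that translates with constant velocity $We_z$ and has initial vorticity $\bar\omega=q\,re_\varphi$, where $q\in C_c^\infty(\Pi)$. We set $\bar u=\BS\bar\omega$ and write the velocity in the moving frame as
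\[
U=\bar u-We_z=\frac1r\left(\partial_r\psi\,e_z-\partial_z\psi\,e_r\right).
\]
The ring is {\em simple} if $\supp q$ lies in the interior of a closed topological disc $D\subset\Pi$, bounded by a level curve of $\psi$, in which $\psi$ has exactly one critical point $x_0$, and this point is nondegenerate. A simple ring is {\em elliptic} if the eigenvalues $h_1,h_2$ of $\nabla^2\psi(x_0)$ are different.
\end{definition}

The equation for a ring is $[U,\bar\omega]=0$, or $U\cdot\nabla q=0$. No sign or monotonicity of $q$ is required in Definition \ref{D.ring}. For a simple ring, $x_0$ is an extremum of $\psi$, and $D\setminus\{x_0\}$ is filled with closed streamlines. We label them by the value of $\psi$, which ranges over a bounded interval $I$, and denote their periods by $P(\psi)$. The solid torus generated by $D$ is called $\T$.

In the moving frame, the linearized equation is $\partial_tw=Lw$, where
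\[
L=A+B,\qquad Aw=-[U,w],\qquad Bw=[\bar\omega,\BS w].
\]
It preserves the azimuthal number and the condition $\supp w\subset\T$. We let $L_n=A+B_n$ be the resulting operator on $L^2(D;\C^3)$ for azimuthal number $n$. By Lemma \ref{L.semigroup} below, its spectrum in $\{\Re\lambda>0\}$ consists of isolated eigenvalues, and the eigenfunctions are smooth and divergence-free. Each of them is thus the vorticity of a growing mode of finite energy.

\subsection{Short waves}

For $\alpha\in\R$, let $\Xi=\alpha\nabla\psi+r^{-1}e_\varphi$ be the gradient of the phase $\alpha\psi+\varphi$. Along a closed streamline, consider the periodic system
\begin{equation}\label{amp}
\dot b=b\cdot\nabla U-(\bar\omega\cdot\Xi)\,\frac{\Xi\times b}{|\Xi|^2},\qquad b(t)\in\R^3.
\end{equation}
This is the amplitude equation of geometric optics \cite{FriedlanderVishik,LifschitzHameiri}, written for the vorticity. Note that $\bar\omega\cdot\Xi=q$.

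Let $M(\psi,\alpha)$ be the monodromy matrix of \eqref{amp}. The phase is a first integral of $U$, so $\Xi\cdot b$ is conserved. The system is also trace-free. Hence the eigenvalues of $M$ are $1,m,1/m$, where $m$ is real or $|m|=1$. We define
\[
\Lambda(\psi,\alpha)=\begin{cases}P(\psi)^{-1}\log m&\mbox{if $M$ has a real eigenvalue $m>1$,}\\0&\mbox{otherwise,}\end{cases}
\qquad \mu=\sup_{I\times\R}\Lambda.
\]
The function $\Lambda$ is bounded and continuous. It tends to zero as $|\alpha|\to\infty$ for fixed $\psi$, because the last term in \eqref{amp} then disappears and the remaining system has only linear growth (Lemma \ref{L.flow}).

\subsection{Main results}

The first theorem shows that the exponents $\Lambda$ describe the asymptotic distribution of true eigenvalues. Let
\[
S=\left\{\lambda\in\C:\ \Re\lambda>0,\ |\Im\lambda|<\pi/\sup P\right\}.
\]

\begin{theorem}\label{T1}
For every simple vortex ring and every $\phi\in C_c(S)$,
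\begin{equation}\label{weyl}
\lim_{n\to\infty}\frac1n\sum_{\lambda\in\spec L_n}\phi(\lambda)=\frac1{2\pi}\iint_{\{\Lambda>0\}}\phi\big(\Lambda(\psi,\alpha)\big)\,d\psi\,d\alpha,
\end{equation}
where eigenvalues are counted with algebraic multiplicity. If the ring is elliptic, then $\mu>0$. In that case, for every open set that meets $(0,\mu]$ there is $c>0$ such that the set contains at least $cn$ eigenvalues of $L_n$ for all large $n$.
\end{theorem}

The second theorem is nonlinear. Let $\mathcal M$ be the set of all images of $\bar u$ under isometries of $\R^3$, and let $\exp(\delta\xi)$ be the flow of a vector field $\xi$ at time $\delta$.

\begin{theorem}\label{T2}
Consider an elliptic vortex ring, and let $0<\sigma<\mu$. There are a divergence-free field $\xi\in C_c^\infty(\R^3;\R^3)$ and constants $c,\delta_0>0$ with the following property. For $0<\delta<\delta_0$ and $0\le\nu\le\delta^2$, the solution of \eqref{euler} with initial vorticity $\exp(\delta\xi)_*\bar\omega$ is smooth up to a time $t_\delta\le\sigma^{-1}|\log\delta|$, and
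\[
\inf_{v\in\mathcal M}\|u(t_\delta)-v\|_{L^2(\R^3)}\ge c.
\]
\end{theorem}

The initial velocities converge to $\bar u$ in every Sobolev norm as $\delta\to0$. They are obtained by bending the vortex lines of the ring, so the instability is not caused by a change of circulation or topology.

We turn to thin rings. A {\em profile} is a function $f\in C^\infty(\R)$ that vanishes near $-\infty$, is nondecreasing on $(-\infty,0]$, and satisfies $f(0)>0$. Let $\Psi_0=\Psi_0(|X|)$ be the radial solution of
\[
-\Delta\Psi_0=f(\Psi_0)\quad\mbox{in }\R^2,\qquad\Psi_0(0)=0.
\]
It decreases strictly to $-\infty$. Hence $F_0=f(\Psi_0)$ is a smooth, compactly supported, radially nonincreasing vorticity distribution, and every nonzero distribution of this kind arises in this way. After a dilation we may assume that $F_0$ is supported in the closed unit disc. We put $\Gamma=\int F_0$ and $\mathcal B=\{|X|\le2\}$.

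\begin{definition}\label{D.thin}
A family of vortex rings $(q_\eps,\psi_\eps,W_\eps)$ is {\em thin with profile $f$} if the following holds in the variable $X$ defined by $x=(1,0)+\eps X$. The functions $\Psi_\eps(X)=\psi_\eps(x)-\psi_\eps(1,0)$ satisfy $\nabla\Psi_\eps(0)=0$ and converge to $\Psi_0$ in $C^2(\mathcal B)$ as $\eps\to0$, and
\[
q_\eps=\eps^{-2}f_\eps(\Psi_\eps)\,\mathbf 1_{\mathcal B},
\]
where the $f_\eps$ are smooth, vanish on $(-\infty,\Psi_0(3/2)]$, and converge to $f$ in $C^3_{\rm loc}$.
\end{definition}

\begin{theorem}\label{T3}
Every profile admits a thin family of vortex rings. In any thin family, the rings are simple and elliptic for all small $\eps$, and
\[
W_\eps=\big(1+o(1)\big)\frac{\Gamma}{4\pi}|\log\eps|,\qquad\liminf_{\eps\to0}\frac{\mu_\eps}{W_\eps}\ge\frac{27}{64}.
\]
In particular, all sufficiently thin rings are unstable in the sense of Theorems \ref{T1} and \ref{T2}.
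\end{theorem}

The variable $W_\eps t$ is the time of the binormal curvature flow for the unit circle. Measured in this time, the growth rate stays bounded away from zero as $\eps\to0$.

The results have the following limitations. The constant $c$ in Theorem \ref{T2}, and the first $n$ for which $L_n$ is unstable, depend on the ring in a way that we do not quantify. We do not treat rings with swirl, discontinuous cores, or the nonlinear problem in the degenerate case $h_1=h_2$.

\subsection{Method of this paper}\label{S.method}

The formal theory perturbs individual waves on the straight column. For a smooth core this is delicate, because the relevant frequency, zero, lies in the essential spectrum of the column. We keep the ring fixed instead, let $n\to\infty$, and count eigenvalues without constructing any of them.

The transport operator $A$ acts on each streamline separately, as an operator $A_\psi$. Let $B_{\psi,\alpha}$ be multiplication by the matrix $b\mapsto-q\,\Xi\times b/|\Xi|^2$ on that streamline. For $\Re\lambda>0$ we set
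\[
T_n(\lambda)=(\lambda-A)^{-1}B_n,\qquad T_{\psi,\alpha}(\lambda)=(\lambda-A_\psi)^{-1}B_{\psi,\alpha}.
\]
We parametrize each streamline by the normalized time $\vartheta=t/P\in\R/\Z$, so that $r\,dr\,dz=P\,d\psi\,d\vartheta$. Norms and adjoints of these operators refer to the measures $d\psi\,d\vartheta$ and $d\vartheta$.

\begin{prop}\label{P1}
Let the ring be simple, let $a>0$, and put $\varrho=|\psi-\psi(x_0)|^{1/2}$. Uniformly for $\Re\lambda\ge a$ and large $n$,
\begin{equation}\label{bounds}
\|T_n\|+\|T_{\psi,\alpha}\|\lesssim\frac1{\Re\lambda},\qquad\|T_n\|_{\HS}^2\lesssim n,\qquad\|T_{\psi,\alpha}\|_{\HS}^2\lesssim\frac1{(1+\varrho|\alpha|)^2}.
\end{equation}
For every word $\mathsf w$ of length at least two in two letters,
\begin{equation}\label{traces}
\lim_{n\to\infty}\frac1n\tr\mathsf w(T_n,T_n^*)=\frac1{2\pi}\iint_{I\times\R}\tr\mathsf w(T_{\psi,\alpha},T_{\psi,\alpha}^*)\,d\psi\,d\alpha.
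\end{equation}
\end{prop}

The last bound in \eqref{bounds} is integrable over $I\times\R$, since $|d\psi|=2\varrho\,d\varrho$.

For operators that are far from normal, convergence of traces does not in general determine the distribution of eigenvalues. Here it does, because within $S$ the spectra of the streamline problems lie on a segment, which has zero area and does not disconnect $S$. A maximum principle then identifies the limit of $n^{-1}\log|\dett(1-T_n)|$ in all of $S$. This potential-theoretic idea comes from the theory of non-self-adjoint Toeplitz matrices; see Widom \cite{Widom} and Tilli \cite{Tilli}. It requires no resolvent estimate for $L_n$ and no analysis of critical layers.

The positivity of $\mu$ is the elliptical instability of \cite{Bayly86,Waleffe}, for which we include a proof valid at every eccentricity. Theorem \ref{T2} follows from Theorem \ref{T1} by Grenier's method \cite{Grenier}. Theorem \ref{T3} rests on an expansion of the ring to second order in $\eps$.

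\section{Strain and resonance: Heuristics for the Widnall instability}\label{S.heur}

This section is formal and is not used in the proofs.

Consider a ring of unit radius and circulation $\Gamma$, and write $\ell=|\log\eps|$. Near the core, the part of the stream function that is proportional to $\ell$ is
\[
\frac{\Gamma\ell}{2\pi}\sqrt r\left(1+\frac3{16}\big((r-1)^2+z^2\big)+\dots\right)-\frac W2r^2.
\]
The term linear in $r-1$ vanishes when $W=\Gamma\ell/4\pi$, which is the binormal law. The quadratic term is then
\[
\frac{3\Gamma\ell}{32\pi}\big(z^2-(r-1)^2\big).
\]
This is a plane strain of rate $\frac34W$, and no choice of frame removes it. It makes the streamlines of the core slightly elliptical.

A core that rotates with angular velocity $\Omega$ carries inertial waves of frequency $2\Omega\cos\theta$, where $\theta$ is the angle between the wave vector and the vorticity. A fluid particle meets the strain with frequency $2\Omega$. The waves with $\cos\theta=\frac12$ are therefore in parametric resonance, and they grow at $\frac9{16}$ times the strain rate. This accounts for the number $\frac{27}{64}=\frac9{16}\cdot\frac34$.

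In the frame of the ring, the resonant waves do not oscillate. Waves on neighboring streamlines therefore stay in phase, although the streamlines have different periods. One may then regard $\Lambda(\psi,\alpha)$ as a real Hamiltonian with one degree of freedom, with $1/n$ in the role of Planck's constant. The Bohr--Sommerfeld rule assigns one eigenvalue to each cell of area $2\pi/n$, and this is \eqref{weyl}.

\section{Proofs}\label{S.proofs}

We first collect some facts about the streamlines and the linearized operator. We then prove the three theorems, and finally Proposition \ref{P1}.

\subsection{Streamlines and the linearized operator}

Let the ring be simple, and let $\Phi_t$ be the flow of $U$ in $\T$.

\begin{lemma}\label{L.flow}
The period is a smooth positive function on $D$, and $\|\Phi_t\|_{C^k(\T)}\le C_k(1+|t|)^k$. The origin of $\vartheta$ can be chosen so that $(\varrho,\vartheta)$ are smooth coordinates on $D\setminus\{x_0\}$ and, for points $x,y$ with coordinates $(\varrho,\vartheta)$, $(\varrho',\vartheta')$,
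\begin{equation}\label{bilip}
|x-y|\gtrsim|\varrho-\varrho'|+(\varrho+\varrho')\dist(\vartheta-\vartheta',\Z).
\end{equation}
\end{lemma}

\begin{proof}
By the Morse lemma, and because there are no other critical points, $D$ can be identified smoothly with a round disc in such a way that $\varrho$ is the radius. The field $U$ becomes a smooth nonvanishing multiple of the rotation field. The period is the angular integral of the modulus of the reciprocal of this multiple, so it is smooth and positive.

For every integer $j$ we have $\Phi_t(x)=\Phi_{t-jP(x)}(x)$. We differentiate this identity and then choose $j$ so that $t-jP(x)$ is bounded. This gives the estimate on $\Phi_t$.

Measure $\vartheta$ from a fixed ray. The passage from polar coordinates to $(\varrho,\vartheta)$ is a diffeomorphism of a compact cylinder that preserves $\varrho$. It is therefore bi-Lipschitz for the polar metric, which gives \eqref{bilip}.
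\end{proof}

For an integer $s\ge0$, let $X^s$ be the space of maps in $H^s(\Pi;\C^3)$ with support in $D$.

\begin{lemma}\label{L.semigroup}
For each $n\in\Z$, the spectrum of $L_n$ in $\{\Re\lambda>0\}$ consists of isolated eigenvalues of finite multiplicity. The eigenfunctions are smooth and divergence-free, and the eigenvalues satisfy $\Re\lambda\le\|\nabla U\|_{L^\infty}$. If $\sigma'>0$ exceeds the supremum of their real parts, then
\[
\|e^{tL_n}\|_{X^s\to X^s}\le C(n,s,\sigma')\,e^{\sigma't}\qquad\mbox{for }t\ge0.
\]
\end{lemma}

\begin{proof}
We have $e^{tA}=(\Phi_t)_*$, and this group grows polynomially on $X^s$ by Lemma \ref{L.flow}. With $v=\BS w$,
\begin{equation}\label{Bn}
B_nw=\curl(v\times\bar\omega)=inq\,v-(v\cdot\nabla q)\,re_\varphi.
\end{equation}
Thus $B_n$ maps $X^s$ to $X^{s+1}$ and is compact on $X^s$. It follows that the essential growth bound of $e^{tL_n}$ on $X^s$ is at most zero. Hence the spectrum in the right half-plane is discrete, and any positive growth bound is attained by an eigenvalue \cite[Section IV.2]{EngelNagel}.

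An eigenfunction satisfies $w=\int_0^\infty e^{-\lambda t}(\Phi_t)_*B_nw\,dt$. So it belongs to every $X^s$, and the eigenvalues do not depend on $s$. It is divergence-free by \eqref{Bn}. The field $\lambda v+U\cdot\nabla v+v\cdot\nabla U$ is then curl-free and square integrable. Testing it with $\bar v$ gives the bound on $\Re\lambda$.
\end{proof}

\subsection{The center of the core}

Let $r_0$ be the radial coordinate of $x_0$. We define the eccentricity and the angular frequency at the center by
\[
\ecc=\frac{|h_1-h_2|}{|h_1+h_2|}\in[0,1),\qquad|\Omega|=\frac{\sqrt{h_1h_2}}{r_0}.
\]

\begin{lemma}\label{L.elliptic}
If $\ecc>0$, then $\mu>0$. Moreover $\mu\ge|\Omega|\left(\frac9{16}\ecc-C\ecc^2\right)$ with an absolute constant $C$.
\end{lemma}

The reduction to Hill's equation in the following proof goes back to Waleffe \cite{Waleffe}.

\begin{proof}
In a suitable positive orthonormal frame with $e_3=e_\varphi$, the linearization of $U$ at $x_0$ annihilates $e_3$ and acts on the meridian plane by
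\[
\sfA=\Omega\begin{pmatrix}0&-E\\E^{-1}&0\end{pmatrix},\qquad E\ge1,\quad\ecc=\frac{E^2-1}{E^2+1}.
\]
The vorticity at $x_0$ is $\zeta e_3$ with $\zeta=\Omega(E+E^{-1})$. On the meridian plane, $\sfA^2=-\Omega^2$ and $\sfA^T=\sfA-\zeta\,e_3\times{}$.

Let $\varrho\to0$ with $\alpha\varrho$ fixed. The period tends to $2\pi/|\Omega|$. The system \eqref{amp} is unchanged when $\Xi$ is multiplied by a constant, so its coefficients converge to those of
\begin{equation}\label{limit}
\dot b=\sfA b+\zeta a,\qquad a=-\frac{\Xi\times b}{|\Xi|^2},\qquad\Xi=\eta+e_3,\qquad\dot\eta=-\sfA^T\eta.
\end{equation}
After a shift in time, $\eta=\beta(-\sin\Omega t,E\cos\Omega t)$, and every $\beta>0$ can be obtained. By continuity of the monodromy, it suffices to find $\beta$ for which \eqref{limit} has a real multiplier larger than one, and to estimate it.

Restrict to $b\perp\Xi$, so that $b=\Xi\times a$. Put $p=e_3\times\eta$ and $\mathsf y=p\cdot b$. Then $\dot p=\sfA p$, and
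\[
a_3=-\frac{\mathsf y}{|\Xi|^2},\qquad p\cdot a=b_3=-\eta\cdot b,\qquad\dot\eta\cdot b+\dot p\cdot a=-(\eta\times\dot\eta)_3\,a_3.
\]
Since $\sfA^Tp=\dot p+\zeta\eta$ and $\sfA^T\dot p=-\Omega^2p+\zeta\dot\eta$, it follows that
\[
\dot{\mathsf y}=2\dot p\cdot b,\qquad\ddot{\mathsf y}=-4\Omega^2\mathsf y+\frac{2\zeta(\eta\times\dot\eta)_3}{|\Xi|^2}\,\mathsf y.
\]
The vectors $p$ and $\dot p$ are independent, so $b\mapsto(\mathsf y,\dot{\mathsf y})$ is an isomorphism on $\Xi^\perp$, with period $2\pi/|\Omega|$.

With $s_0=\beta^2(1+E^2)/2$ we have $2\zeta(\eta\times\dot\eta)_3=4\Omega^2s_0$ and $|\Xi|^2=1+s_0(1+\ecc\cos2\Omega t)$. In terms of $\tau=|\Omega|t$ and $\theta=s_0/(1+s_0)$, the equation becomes
\begin{equation}\label{hill}
\mathsf y''+\left(4-\frac{4\theta}{1+\theta\ecc\cos2\tau}\right)\mathsf y=0.
\end{equation}
The parameter $\theta\in(0,1)$ is at our disposal. By Lemma \ref{L.hill} in the appendix, it can be chosen so that \eqref{hill} has a multiplier less than $-1$ over the period $\pi$. The square of this number is a multiplier of \eqref{limit}. The second part of Lemma \ref{L.hill} gives the lower bound for small $\ecc$, and for the remaining values of $\ecc$ the bound is trivial if $C$ is large.
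\end{proof}

\subsection{Proof of Theorem \ref{T1}}

For $\Re\lambda>0$, define
\begin{align*}
\Theta_n(\lambda)&=\frac1n\log\big|\dett(1-T_n(\lambda))\big|,\\
\Theta(\lambda)&=\frac1{2\pi}\iint\log\big|\dett(1-T_{\psi,\alpha}(\lambda))\big|\,d\psi\,d\alpha.
\end{align*}
By \eqref{det1} and \eqref{bounds}, the functions $\Theta_n$ are subharmonic and locally uniformly bounded above. The integrand of $\Theta$ is subharmonic and has, locally in $\lambda$, an integrable majorant. Hence $\Theta$ is subharmonic as well.

{\bf Step 1}: {\em $\Theta_n(\lambda)\to\Theta(\lambda)>-\infty$ if $\Re\lambda$ is large.}
For such $\lambda$, all the operators in \eqref{bounds} have norm at most $\frac12$, so $|\tr T^j|\le2^{2-j}\|T\|_{\HS}^2$. The claim follows from \eqref{det2}, \eqref{traces} and dominated convergence.

{\bf Step 2}: {\em $\limsup\Theta_n(\lambda)\le\Theta(\lambda)$ whenever $\Re\lambda>0$.}
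Fix $\lambda$, and let $H_n$ and $H_{\psi,\alpha}$ be the self-adjoint operators associated with $T_n$ and $T_{\psi,\alpha}$ as in \eqref{det1}. Their spectra lie in a common interval $[-C,1]$. On this interval the function $t^{-2}(\log(1-t)+t)$ is upper semicontinuous and bounded above. It is therefore the limit of a decreasing sequence of polynomials $p_j$. By \eqref{det1} and \eqref{traces},
\[
\limsup_{n\to\infty}2\Theta_n(\lambda)\le\frac1{2\pi}\iint\tr\Big(H_{\psi,\alpha}^2\,p_j(H_{\psi,\alpha})+T_{\psi,\alpha}^*T_{\psi,\alpha}\Big)\,d\psi\,d\alpha.
\]
As $j\to\infty$, the right-hand side tends to $2\Theta(\lambda)$ by monotone convergence.

{\bf Step 3}: {\em The Laplacian of $\Theta$ in $S$.}
A number $\lambda$ is an eigenvalue of $A_\psi+B_{\psi,\alpha}$ if and only if $e^{\lambda P}$ is an eigenvalue of $M(\psi,\alpha)$, and by Floquet theory the algebraic multiplicities agree. If $\Re\lambda>0$, this eigenvalue of $M$ is real and simple, so $\Im\lambda\in\pi\Z/P$. Consequently $\dett(1-T_{\psi,\alpha})$ has no zero in $S$ if $\Lambda(\psi,\alpha)=0$. Otherwise its only zero in $S$ is $\Lambda(\psi,\alpha)$, and this zero is simple.

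By Step 1, $\Theta$ is not identically $-\infty$, so it is locally integrable. Fubini's theorem gives
\begin{equation}\label{riesz}
\frac1{2\pi}\Delta\Theta=\frac1{2\pi}\iint_{\{\Lambda>0\}}\delta_{\Lambda(\psi,\alpha)}\,d\psi\,d\alpha\qquad\mbox{in }S.
\end{equation}
In particular, $\Theta$ is harmonic in the connected open set $S'=S\setminus(0,\mu]$.

{\bf Step 4}: {\em Conclusion.}
We use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hormander}. By Step 1, every subsequence of $(\Theta_n)$ has a further subsequence that converges in $L^1_{\rm loc}(S)$, and almost everywhere, to a subharmonic function $\Theta_*$. The difference $\Theta_*-\Theta$ is subharmonic in $S'$. It is nonpositive by Step 2, and it vanishes on a nonempty open subset by Step 1. By the strong maximum principle it vanishes in $S'$, and thus almost everywhere in $S$.

It follows that $\Theta_n\to\Theta$ in $L^1_{\rm loc}(S)$, so the positive measures $\Delta\Theta_n$ converge vaguely to $\Delta\Theta$. Since $\frac n{2\pi}\Delta\Theta_n$ is the counting measure of the eigenvalues of $L_n$, formula \eqref{weyl} follows from \eqref{riesz}.

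If the ring is elliptic, then $\mu>0$ by Lemma \ref{L.elliptic}. The continuous function $\Lambda$ takes every value in $(0,\mu)$. Hence the measure \eqref{riesz} charges every open set that meets $(0,\mu]$, which gives the last assertion.\qed

\subsection{Proof of Theorem \ref{T2}}

Let $\sigma_*$ be the supremum of the real parts of the unstable eigenvalues of all the $L_n$, $n\in\Z$. By Theorem \ref{T1} and Lemma \ref{L.semigroup}, $\mu\le\sigma_*<\infty$. We choose an eigenvalue $\lambda$ of some $L_n$, with eigenfunction $w$, such that
\[
\sigma_1:=\Re\lambda>\max\{\sigma,\sigma_*/2\}.
\]

{\bf Step 1}: {\em The initial data.}
On $\T$, define
\[
\tilde\xi=\int_0^\infty e^{-\lambda t}(\Phi_t)_*\BS w\,dt.
\]
This field is smooth and divergence-free, has azimuthal number $n$, and solves $(\lambda-A)\tilde\xi=\BS w$. Since $[U,\bar\omega]=0$,
\[
(\lambda-A)[\bar\omega,\tilde\xi]=[\bar\omega,\BS w]=(\lambda-A)w,
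\]
and therefore $w=[\bar\omega,\tilde\xi]$. The boundary of $\T$ is connected, so $\Re\tilde\xi$ has a vector potential in $\T$. Cutting off this potential, we obtain a divergence-free field $\xi\in C_c^\infty$, supported in $\T$, that equals $\Re\tilde\xi$ near $\supp\bar\omega$. For every $N$, and in every Sobolev norm,
\[
\exp(\delta\xi)_*\bar\omega=\bar\omega+\delta\Re w+\sum_{j=2}^N\delta^jw_j^0+\Oh(\delta^{N+1}).
\]
Each $w_j^0$ is a multiple of an iterated bracket of $\bar\omega$ with $\xi$, and so contains finitely many azimuthal numbers.

{\bf Step 2}: {\em An approximate solution.}
We work in the moving frame. Let $w_0=\bar\omega$ and $w_1=\Re(e^{\lambda t}w)$. For $j\ge2$, solve
\[
(\partial_t-L)w_j=\sum_{i=1}^{j-1}[w_i,\BS w_{j-i}]+\frac{\nu}{\delta^2}\Delta w_{j-2},\qquad w_j(0)=w_j^0.
\]
Each $w_j$ is smooth, divergence-free and supported in $\T$, and it contains finitely many azimuthal numbers. We apply Lemma \ref{L.semigroup} with $\sigma_*<\sigma'<2\sigma_1$. Duhamel's formula and induction on $j$ give
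\[
\|w_j(t)\|_{H^s}+\|\BS w_j(t)\|_{H^{s+1}}\le C_{j,s}\,e^{j\sigma_1t},
\]
uniformly for $\nu\le\delta^2$. Put $\kappa(t)=\delta e^{\sigma_1t}$ and $v^a=\sum_{j=1}^N\delta^j\BS w_j$. As long as $\kappa\le1$, the field $U+v^a$ solves the velocity form of \eqref{euler} up to an error whose $H^3$ norm is at most $C_N\kappa^{N+1}$, and $\|v^a\|_{H^4}\le C_N\kappa$.

{\bf Step 3}: {\em The exact solution.}
Write the exact velocity in the moving frame as $U+v^a+g$. Then $\|g(0)\|_{H^3}\le C_N\delta^{N+1}$. The standard energy estimate \cite[Chapter 3]{MajdaBertozzi} yields
\[
\frac d{dt}\|g\|_{H^3}\le C_0\big(1+\|v^a\|_{H^4}+\|g\|_{H^3}\big)\|g\|_{H^3}+C_N\kappa^{N+1},
\]
where $C_0$ depends only on $U$. Fix $N\ge2$ with $(N+1)\sigma_1>3C_0$. While $\|v^a\|_{H^4}\le1$ and $\|g\|_{H^3}\le1$, Gr\"onwall's inequality gives $\|g\|_{H^3}\lesssim\kappa^{N+1}$. By continuation, there is $\kappa_0\in(0,1)$, independent of $\delta$ and $\nu$, such that the solution stays smooth while $\kappa\le\kappa_0$. During this time,
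\begin{equation}\label{quadratic}
\|v^a+g-\delta\BS w_1\|_{L^2}\lesssim\kappa^2.
\end{equation}

{\bf Step 4}: {\em The distance to $\mathcal M$.}
Since $|\nabla^k\bar u|\lesssim(1+|x|)^{-2-k}$, the image of $\bar u$ in $L^2$ depends smoothly on the isometry, and it tends weakly to zero as the isometry tends to infinity. Thus $\mathcal M$ is a smooth embedded submanifold of $L^2$. Its tangent space $Y$ at $\bar u$ consists of the fields $[Z,\bar u]$, where $Z$ is a Killing field.

The vorticity of $[Z,\bar u]$ is $[Z,\bar\omega]$. Differentiating the family of displaced rings, we see that $[Z(\,\cdot+Wte_z),\bar\omega]$ solves the linearized equation. This solution is affine in $t$, so $L(L[Z,\bar\omega])=0$. On the other hand, $L$ is invertible on the real span of $\Re w$ and $\Im w$. The image of this span under $\BS$ therefore meets $Y$ only at the origin. Since $e^{-\sigma_1t}w_1(t)$ stays in a compact subset of the span that does not contain zero,
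\[
\dist_{L^2}(\delta\BS w_1,Y)\ge c_1\kappa
\]
for some $c_1>0$. Together with \eqref{quadratic}, this gives
\[
\dist_{L^2}(\bar u+v^a+g,\mathcal M)\ge c_1\kappa-C\kappa^2
\]
for small $\kappa$. We fix a small $\kappa_1\le\kappa_0$ for which the right-hand side is positive, and let $t_\delta=\sigma_1^{-1}\log(\kappa_1/\delta)$. The set $\mathcal M$ is invariant under translations, so the same bound holds in the original frame.\qed

\subsection{Proof of Theorem \ref{T3}}\label{S.thin}

On scalar functions of azimuthal number $n\ge0$, the operator $(-\Delta)^{-1}$ has the kernel
\begin{equation}\label{green}
G_n(x,y)=\frac1{2\pi}\sqrt{\frac{r'}r}\;Q_{n-1/2}\left(1+\frac{|x-y|^2}{2rr'}\right)
\end{equation}
with respect to $dy=dr'\,dz'$, where $Q$ is the Legendre function of the second kind. Up to a constant, the stream function of a ring is
\begin{equation}\label{stream}
\psi(x)=\int rr'G_1(x,y)\,q(y)\,dy-\frac W2r^2.
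\end{equation}
Near $t=0$, the function $Q_{1/2}(1+t)+\frac12P_{1/2}(1+t)\log t$ is analytic, where the Legendre function of the first kind satisfies $P_{1/2}(1+t)=1+\frac38t+\Oh(t^2)$. Hence, for $x$ and $y$ near $(1,0)$,
\begin{equation}\label{kernel}
rr'G_1=\mathsf a\log\frac1{|x-y|}+\mathsf b,\qquad\mathsf a=\frac{r^{1/2}r'^{3/2}}{2\pi}\left(1+\frac3{16}|x-y|^2+\dots\right).
\end{equation}
Here $\mathsf a$ and $\mathsf b$ are smooth, and the dots stand for terms that vanish to third order at $x=y=(1,0)$.

Let $\N$ be convolution with $-\frac1{2\pi}\log|X|$, and let $V=f'(\Psi_0)\ge0$. In this subsection $\|\cdot\|$ is the norm of $C^2(\mathcal B)$, $\rho=|X|$ and $\ell=|\log\eps|$.

\begin{lemma}\label{L.linear}
If $\phi(0)=0$, $\nabla\phi(0)=0$, $c\in\R$ and $\beta\in\R^2$, then
\[
\|\phi\|+|c|+|\beta|\lesssim\|\phi-\N(V\phi)-c-\beta\cdot X\|.
\]
The operator $1-\N V$ is invertible on functions of angular frequency two. The solution of $\phi-\N(V\phi)=X_2^2-X_1^2$ in this class satisfies $\phi=\mathsf s\,(X_2^2-X_1^2)+o(\rho^2)$ at the origin, with $\mathsf s\ge1$.
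\end{lemma}

\begin{proof}
The operator $\N V$ is compact on $C^2(\mathcal B)$, so the estimate reduces to injectivity. Suppose that $\phi-\N(V\phi)=c+\beta\cdot X$. We test with $\partial_iF_0=V\partial_i\Psi_0$ and use $\N(V\partial_i\Psi_0)=\partial_i\Psi_0$. This gives $\Gamma\beta=0$.

The components of $\phi$ of angular frequency zero and one solve the ordinary differential equations obtained from $-\Delta\phi=V\phi$. They are regular at the origin, where they have zero value and gradient, so they vanish identically. Then $c=0$ as well.

At frequency $m\ge1$, the operator $\N$ acts as an operator $\N_m$ with the positive kernel
\[
\frac1{2m}\left(\frac{\min(\rho,\rho')}{\max(\rho,\rho')}\right)^m\rho'.
\]
This is at most $1/m$ times the kernel of $\N_1$. The function $\chi=-\Psi_0'$ is comparable to $\rho$ on $\mathcal B$ and satisfies $\N_1(V\chi)=\chi$. Hence $\N_mV$ has norm at most $1/m$ with respect to $\sup|\phi|/\chi$, and the components with $m\ge2$ vanish too.

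For $m=2$, invertibility follows from the Fredholm alternative. The radial part of the solution is $\sum_{j\ge0}(\N_2V)^j\rho^2\ge\rho^2$, which gives $\mathsf s\ge1$.
\end{proof}

{\bf Step 1}: {\em The rescaled equation.}
Consider a thin family, and put $F_\eps=f_\eps(\Psi_\eps)$ and $\Gamma_\eps=\int_{\mathcal B}F_\eps$, so that $\Gamma_\eps\to\Gamma$. Since $\Psi_\eps\to\Psi_0$ in $C^2$, the rings are simple for small $\eps$. We may take for $D$ the set $\{\Psi_\eps\ge\Psi_0(7/4)\}$.

We insert \eqref{kernel} into \eqref{stream} and write $\log\frac1{|x-y|}=\ell+\log\frac1{|X-Y|}$. The term that multiplies $\ell$ is
\[
\int\mathsf a\,F_\eps\,dY=\mbox{const}+\Big(\frac{\eps\Gamma_\eps}{4\pi}e_1+\Oh(\eps^2)\Big)\cdot X+\frac{\eps^2\Gamma_\eps}{2\pi}\Big(\frac3{16}|X|^2-\frac18X_1^2\Big)+\Oh(\eps^3).
\]
The term with $\mathsf b$ is affine in $X$, with slope $\Oh(\eps)$, up to an error $\Oh(\eps^2)$. We collect the linear parts of these two terms and of $-\frac12W_\eps r^2$ in $\beta\cdot X$, so that
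\begin{equation}\label{beta}
\beta=\eps\Big(\frac{\Gamma_\eps\ell}{4\pi}-W_\eps\Big)e_1+\Oh(\eps).
\end{equation}
We use \eqref{beta} to eliminate $W_\eps$ from the term $-\frac12W_\eps\eps^2X_1^2$. The result is the following identity in $C^2(\mathcal B)$:
\begin{equation}\label{rescaled}
\Psi_\eps=\N F_\eps+\eps\N'F_\eps+c+\beta\cdot X+\frac{3\Gamma_\eps}{32\pi}\eps^2\ell\,(X_2^2-X_1^2)+\Oh\big(\eps^2+\eps|\beta|\big).
\end{equation}
Here $\N'$ has the kernel $-\frac1{4\pi}(X_1+3Y_1)\log|X-Y|$. It maps radial functions to functions of angular frequency one.

{\bf Step 2}: {\em The first order.}
Let $\bar\Psi$ be the angular average of $\Psi_\eps$, and let $\phi=\Psi_\eps-\bar\Psi$. Then $\phi(0)=0$, $\nabla\phi(0)=0$ and $\|\phi\|\to0$. In $C^1$ we have
\[
F_\eps=f_\eps(\bar\Psi)+V_\eps\phi+\Oh(\|\phi\|^2),\qquad V_\eps=f_\eps'(\bar\Psi)\to V.
\]
The nonradial part of \eqref{rescaled} therefore reads
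\[
\phi-\N(V\phi)-\beta\cdot X=o\big(\|\phi\|+|\beta|\big)+\Oh(\eps).
\]
By Lemma \ref{L.linear}, $\|\phi\|+|\beta|\lesssim\eps$. In view of \eqref{beta}, $W_\eps=\Gamma_\eps\ell/4\pi+\Oh(1)$.

{\bf Step 3}: {\em The second order.}
Let $\phi_2$ be the component of $\phi$ of angular frequency two. Since $V_\eps$ is radial and $\N'f_\eps(\bar\Psi)$ has frequency one, \eqref{rescaled} and Step 2 give
\[
\phi_2-\N(V_\eps\phi_2)=\frac{3\Gamma_\eps}{32\pi}\eps^2\ell\,(X_2^2-X_1^2)+\Oh(\eps^2).
\]
Hence $\phi_2/(\eps^2\ell)$ converges in $C^2$ to $3\Gamma/32\pi$ times the solution in Lemma \ref{L.linear}. The trace-free part of $\nabla^2\Psi_\eps(0)$ is $\nabla^2\phi_2(0)$. In the original variables this means that
\[
|h_1-h_2|=\big(\mathsf s+o(1)\big)\frac{3\Gamma\ell}{8\pi},\qquad|h_1+h_2|=\frac{f(0)+o(1)}{\eps^2}.
\]
So the ring is elliptic, $\ecc\to0$, and
\[
|\Omega|\,\ecc=\big(1+o(1)\big)\frac{|h_1-h_2|}2=\Big(\frac34\mathsf s+o(1)\Big)W_\eps.
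\]
Lemma \ref{L.elliptic} now yields $\liminf\mu_\eps/W_\eps\ge\frac{27}{64}\mathsf s\ge\frac{27}{64}$.

{\bf Step 4}: {\em Existence.}
Thin rings go back to Fraenkel \cite{Fraenkel}; the following argument gives them in the form needed here. Take $f_\eps=f$, and consider the functions $\Psi\in C^2(\mathcal B)$ that are even in $X_2$ and satisfy $\Psi(0)=0$, $\nabla\Psi(0)=0$. In \eqref{stream}, substitute
\[
q=\eps^{-2}f(\Psi)\mathbf 1_{\mathcal B},\qquad W=\frac\ell{4\pi}\int_{\mathcal B}f(\Psi)\,dX-\frac{\beta_1}\eps,
\]
and replace the additive constant by a free parameter $c$. By the expansion of Step 1, the resulting equation for $(\Psi,c,\beta_1)$ converges as $\eps\to0$, together with its first derivative, to
\[
\Psi-\N f(\Psi)-c-\beta_1X_1=0.
\]
The limit equation is solved by $\Psi_0$, with $\beta_1=0$. Its linearization has index zero, because two constraints are balanced by two parameters, and it is injective by Lemma \ref{L.linear}. The implicit function theorem gives solutions $\Psi_\eps\to\Psi_0$. They are smooth by elliptic regularity, and $q_\eps$ is constant along streamlines. Hence they define a thin family.\qed

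\subsection{Proof of Proposition \ref{P1}}

{\bf Step 1}: {\em The kernel of $B_n$.}
On vector fields of azimuthal number $n$, the operator $(-\Delta)^{-1}$ acts on $w_z$ through $G_n$ and on $w_r\pm iw_\varphi$ through $G_{n\pm1}$. The curl equals $(\nabla_{r,z}+inr^{-1}e_\varphi)\times{}$ plus a multiplication operator that does not depend on $n$.

Write the argument of $Q_{n-1/2}$ in \eqref{green} as $\cosh d$, so that $2\sinh(d/2)=|x-y|/\sqrt{rr'}$. We use the classical asymptotic formula
\[
(-\partial_d)^jQ_{n-1/2}(\cosh d)=n^j\Big(\frac d{\sinh d}\Big)^{1/2}K_j(nd)\,\big(1+\Oh(n^{-1})\big),\qquad j=0,1,
\]
which holds uniformly for $d>0$ \cite[(14.15.14)]{DLMF}. Here $K_0$ and $K_1$ are the modified Bessel functions. Together with \eqref{Bn}, it shows that the kernel of $B_n$ with respect to $dy$ has the form $n^2k_n(x,n(x-y))$, where
\begin{equation}\label{kbound}
|k_n(x,Y)|\lesssim\frac{e^{-c|Y|}}{|Y|}
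\end{equation}
for some $c>0$. Moreover, uniformly in $x$ and locally uniformly in $Y\ne0$,
\[
k_n(x,Y)b\to k(x,Y)b:=\frac{iq(x)}{2\pi}\Big(\nabla_Y+\frac ire_\varphi\Big)K_0\Big(\frac{|Y|}r\Big)\times b.
\]
The Fourier transform of $\frac1{2\pi}K_0(|Y|/r)$ is $(|\eta|^2+r^{-2})^{-1}$. Therefore
\begin{equation}\label{symbol}
\int e^{-i\alpha Y\cdot\nabla\psi(x)}\,k(x,Y)b\,dY=-q\,\frac{\Xi\times b}{|\Xi|^2}=B_{\psi,\alpha}b.
\end{equation}

{\bf Step 2}: {\em The bounds.}
The operator $(\lambda-A_\psi)^{-1}$ has the kernel
\[
R_\psi(\vartheta,\vartheta')=P\sum_te^{-\lambda t}\,D\Phi_t(\psi,\vartheta'),
\]
where the sum runs over all $t>0$ with $t/P\equiv\vartheta-\vartheta'$ modulo $1$. By Lemma \ref{L.flow}, this kernel is uniformly bounded for $\Re\lambda\ge a$. It is continuous in all variables where $\vartheta\ne\vartheta'$, and the operator has norm $\Oh(1/\Re\lambda)$. By \eqref{kbound} and Young's inequality, $\|B_n\|\lesssim1$. Also $|B_{\psi,\alpha}|\lesssim|\Xi|^{-1}\lesssim(1+\varrho|\alpha|)^{-1}$. This proves the first and the third bound in \eqref{bounds}.

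Let $x$ and $y$ have coordinates $(\psi,\vartheta)$ and $(\psi',\vartheta')$. The kernel of $T_n$ with respect to $d\psi'\,d\vartheta'$ is
\begin{equation}\label{tn}
t_n(x,y)=\frac{P(\psi')}{r'}\int_{\R/\Z}R_\psi(\vartheta,\vartheta'')\,n^2k_n\big(x'',n(x''-y)\big)\,d\vartheta'',
\end{equation}
where $x''$ has coordinates $(\psi,\vartheta'')$. From \eqref{bilip} and \eqref{kbound} we obtain, with a smaller $c$,
\begin{equation}\label{tbound}
|t_n(x,y)|\lesssim\frac n{\varrho+\varrho'}\,\gamma\big(n|\varrho-\varrho'|\big),\qquad\gamma(s)=\int_s^\infty e^{-c\tau}\,\frac{d\tau}\tau.
\end{equation}
The function $\gamma$ belongs to $L^1\cap L^2(0,\infty)$. Since $|d\psi\,d\psi'|=4\varrho\varrho'\,d\varrho\,d\varrho'$, it follows that
\[
\|T_n\|_{\HS}^2\lesssim n^2\iint\gamma\big(n|\varrho-\varrho'|\big)^2\,d\varrho\,d\varrho'\lesssim n.
\]
If $\chi_\delta$ denotes the indicator function of $\{\varrho>\delta\}$, the same computation gives
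\begin{equation}\label{cutoff}
\|T_n-\chi_\delta T_n\chi_\delta\|_{\HS}^2\lesssim\delta n.
\end{equation}

{\bf Step 3}: {\em The limit of the kernel.}
Fix $\psi$ in the interior of $I$, $s\ne0$ and $\vartheta\ne\vartheta'$. Let $x_n$ and $y_n$ have coordinates $(\psi_n,\vartheta)$ and $(\psi_n-s/n,\vartheta')$, where $\psi_n\to\psi$, and let $y=\lim y_n$. In \eqref{tn}, substitute $\vartheta''=\vartheta'+\tau/n$. Then
\[
n(x''-y_n)\to Y(s,\tau):=s\,\partial_\psi y+\tau\,\partial_\vartheta y.
\]
By \eqref{bilip}, \eqref{kbound} and dominated convergence,
\[
\frac1nt_n(x_n,y_n)\to t_\psi(\vartheta,\vartheta',s):=R_\psi(\vartheta,\vartheta')\,\frac{P(\psi)}{r'}\int_\R k\big(y,Y(s,\tau)\big)\,d\tau.
\]
We have $Y\cdot\nabla\psi(y)=s$ and $dY=(P/r')\,ds\,d\tau$. So, by \eqref{symbol}, the Fourier transform $\int e^{-i\alpha s}t_\psi(\vartheta,\vartheta',s)\,ds$ is the kernel of $T_{\psi,\alpha}$. In the same way, the rescaled kernel of $T_n^*$ converges to $t_\psi(\vartheta',\vartheta,-s)^*$, whose Fourier transform is the kernel of $T_{\psi,\alpha}^*$.

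{\bf Step 4}: {\em The traces.}
Let $\mathsf w$ have length $j\ge2$. By \eqref{bounds} and \eqref{cutoff}, replacing $T_n$ by $\chi_\delta T_n\chi_\delta$ changes $n^{-1}\tr\mathsf w(T_n,T_n^*)$ by $\Oh(\delta^{1/2})$, uniformly in $n$.

After this replacement, the trace is the integral of a cyclic product of $j$ kernels over points $(\psi_i,\vartheta_i)$ with $\varrho_i>\delta$. Put $s_i=n(\psi_i-\psi_{i+1})$, with indices modulo $j$, so that $\sum s_i=0$. We take $\psi_1$, $s_1,\dots,s_{j-1}$ and the angles as variables of integration. The Jacobian is $n^{1-j}$. Hence the trace divided by $n$ is the integral of the product of the $j$ kernels, each divided by $n$.

By \eqref{tbound}, this product is bounded by $C_\delta\prod_i\gamma(c|s_i|)$, which is integrable over $\{\sum s_i=0\}$. We can therefore pass to the limit with Step 3. For matrix-valued functions $g_i\in L^1\cap L^2(\R)$,
\[
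\int_{\{\sum s_i=0\}}g_1(s_1)\cdots g_j(s_j)\,ds_1\cdots ds_{j-1}=\frac1{2\pi}\int\hat g_1(\alpha)\cdots\hat g_j(\alpha)\,d\alpha.
\]
The limit is thus the right-hand side of \eqref{traces}, restricted to $\{\varrho>\delta\}$. Finally we let $\delta\to0$, using the last bound in \eqref{bounds}.\qed

\section*{Appendix}

We prove the facts about Hill's equation that were used in Lemma \ref{L.elliptic}.

\begin{lemma}\label{L.hill}
For every $\ecc\in(0,1)$ there is $\theta\in(0,1)$ such that \eqref{hill} has a multiplier less than $-1$ over the period $\pi$. For $\theta=\frac34$ and small $\ecc>0$, the multipliers are real and equal to $-1\pm\frac{9\pi}{16}\ecc+\Oh(\ecc^2)$.
\end{lemma}

\begin{proof}
Let $V_\theta=4\theta/(1+\theta\ecc\cos2\tau)$ for $\theta\in[0,1]$. We use the standard theory of even periodic potentials \cite[Chapters 1 and 2]{MagnusWinkler}. The two lowest antiperiodic eigenvalues of $-\partial_\tau^2+V_\theta$ are the ground state energies $E_1(\theta)$ and $E_2(\theta)$ on $(0,\pi/2)$ with Neumann--Dirichlet and Dirichlet--Neumann conditions. If $4$ lies strictly between them, then \eqref{hill} has a multiplier less than $-1$.

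These two energies are different for $\theta>0$. Indeed, if both were equal to $E$, the positive ground states $y_1$ and $y_2$ would satisfy
\[
\big(y_1'y_2'+(E-V_\theta)y_1y_2\big)'=-V_\theta'\,y_1y_2.
\]
The expression in parentheses vanishes at $0$ and at $\pi/2$, while the right-hand side is negative in between. This is impossible.

For $\theta=0$, both energies equal $1$. For $\theta=1$, the positive periodic function $1+\ecc\cos2\tau$ solves \eqref{hill}. Then $4$ is the lowest periodic eigenvalue, and both energies exceed $4$. By continuity, $E_1+E_2=8$ for some $\theta\in(0,1)$, which proves the first claim.

For $\theta=\frac34$, the equation is $\mathsf y''+\big(1+\frac94\ecc\cos2\tau+\Oh(\ecc^2)\big)\mathsf y=0$. By variation of constants, its monodromy matrix is
\[
-\begin{pmatrix}1&0\\0&1\end{pmatrix}+\frac{9\pi}{16}\,\ecc\begin{pmatrix}0&1\\1&0\end{pmatrix}+\Oh(\ecc^2).
\]
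This gives the second claim.
\end{proof}

\end{document}
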